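\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\He}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Vertical projections in the Heisenberg group]{Vertical projections in the Heisenberg group for sets of dimension greater than 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} Almost every vertical projection of an analytic set $A$ in the first Heisenberg group is shown to have Hausdorff dimension at least $\min\{\dim A,3\}$. This settles a conjecture of Balogh, Durand-Cartagena, F\"assler, Mattila and Tyson, which was open for $2<\dim A<3$. When $\dim A>3$, the angles for which the projection has zero area form a set of dimension at most $4-\dim A$, and this bound is sharp. The sharp range of averaged $L^q$ inequalities for projections of Frostman measures is also found. The main tools are the group Fourier transform and decoupling for the cone in $\R^3$. \end{abstract}
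\maketitle

\section{Introduction}
The first Heisenberg group $\He$ is the set $\mathbb{C}\times\R$ with the group law
\[ (z,t)\ast(\zeta,\tau)=\left(z+\zeta,\ t+\tau+\tfrac12\im(\overline{z}\zeta)\right). \]
An angle $\theta$ determines a horizontal subgroup and a vertical subgroup,
\[ \mathbb{V}_\theta=\R e^{i\theta}\times\{0\},\qquad \mathbb{V}_\theta^\perp=\R ie^{i\theta}\times\R. \]
The vertical projection $P_\theta=P_{\mathbb{V}_\theta^\perp}$ sends $p\in\He$ to the unique point at which the coset $p\ast\mathbb{V}_\theta$ meets $\mathbb{V}_\theta^\perp$. Distances in $\He$ and in its subsets are measured with the Kor\'anyi metric
\[ d_{\He}(p,p')=\lVert (p')^{-1}\ast p\rVert_{\He},\qquad \lVert(z,t)\rVert_{\He}=\left(|z|^4+16t^2\right)^{1/4}. \]
The corresponding Hausdorff measures and dimension are written $\mathcal{H}^s_{\He}$ and $\dim$, and Euclidean Hausdorff dimension is written $\dim_E$. On each plane $\mathbb{V}_\theta^\perp$, the measure $\mathcal{H}^3_{\He}$ is a constant multiple of area. The main result is as follows.

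\begin{theorem}\label{main} Let $A\subseteq\He$ be an analytic set.
\begin{enumerate}
\item For a.e.~$\theta\in[0,\pi)$,
\[ \dim P_\theta(A)\geq\min\{\dim A,3\}. \]
\item If $\dim A>3$, then
\[ \dim_E\left\{\theta\in[0,\pi):\mathcal{H}^3_{\He}(P_\theta(A))=0\right\}\leq 4-\dim A. \]
\end{enumerate}
\end{theorem}

Both parts are sharp. For the first, this is shown by subsets of the $t$-axis and by unions of vertical lines (see \cite[Section~1.1]{FO}). For the second, see Remark~\ref{sharpexceptional}.

Part (1), together with the almost sure positivity of area for $\dim A>3$, was conjectured by Balogh, Durand-Cartagena, F\"assler, Mattila and Tyson \cite[Conjecture~1.5]{BDFMT}, who proved it for $\dim A\leq1$. F\"assler and Orponen \cite{FO} proved part (1) for $\dim A\leq2$ and for $\dim A=3$, and obtained the lower bound $\max\{2,2\dim A-3\}$ in between. Harris \cite{harris} proved that the exceptional set in part (2) has Lebesgue measure zero. For $2<\dim A<3$, Harris \cite{harrispacking} later proved the conjectured bound for the \emph{packing} dimension of the projections. He also improved the Hausdorff dimension bound for $2<\dim A<(17+\sqrt{33})/8$, though to a value smaller than $\dim A$. The new case of part (1) is therefore $2<\dim A<3$. The case $\dim A\leq2$ will be quoted from \cite{FO}, and the rest of Theorem~\ref{main} is proved here without using the earlier projection theorems.

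The difficulty in part (1) is that a Kor\'anyi ball of radius $M^{-1}$ in $\mathbb{V}_\theta^\perp$ is an $M^{-1}\times M^{-2}$ rectangle, so that vertical frequencies much larger than $M$ must be controlled. As in \cite{harrispacking}, the proof combines a projection estimate at the Euclidean scale $M^{-1}$ with an estimate of local smoothing type related to the height of the projection. The use of the height originates in \cite{FO}. The new point is to retain the horizontal coordinate in the second estimate. In the variables $(z^2/4,t)$ the height is a linear function, whose gradient moves along the light cone as $\theta$ varies. Resolving the horizontal coordinate at scale $M^{-1}$ thickens this cone by about $M$, and the decoupling theorem of Bourgain and Demeter \cite{BD} applies to the thickened cone. The decoupled pieces satisfy a sharp $L^2$ bound, because nearly vertical frequencies avoid the set where the underlying oscillatory integral degenerates. The use of cone decoupling in problems of this kind goes back to Wolff \cite{wolff}; for the linear projections which appear after the change of variables, see Gan, Guth and Maldague \cite{GGM}.

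Section~\ref{projections} supplies the estimate at the Euclidean scale, and proves part (2). It is shown in Theorem~\ref{quantitative} that the average of $\lVert P_{\theta\#}\mu\rVert_2^2$ is bounded by the 3-dimensional Riesz energy of $\mu$ in the Kor\'anyi metric. It is also shown that $s$-dimensional Frostman measures, with $3<s<4$, satisfy an averaged $L^q$ inequality for $1<q<(5-s)/(4-s)$, and Remark~\ref{sharpq} shows that no larger $q$ is possible. The exponent $q=3/2$ was obtained in \cite[Theorem~3.1]{harris}. The remark following that theorem asks about larger exponents, and records the conjecture, attributed there to F\"assler and Orponen, that the projections lie in $L^2$; a discretised $L^2$ bound with a small power loss is in \cite{FO}. The proof here uses the group Fourier transform instead of point-plate incidences. This transform has previously been applied to Radon and X-ray transforms on $\He$ by Strichartz \cite{strichartz} and Flynn \cite{flynn}, and to energies of measures by Rom\'an-Garc\'ia \cite{roman}.

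In Section~\ref{intersections}, part (1) is deduced from a stronger statement (Theorem~\ref{slices}). If $0<\beta<\min\{\dim A-2,1\}$, then for all $\theta$ outside a set of dimension less than 1, there is a positive length set of heights at which $P_\theta(A)$ meets the horizontal line of that height in dimension at least $\beta$. For a.e.~$\theta$, this was conjectured in \cite[Section~1.1]{harrispacking}.

\section{Preliminaries}

Closed Kor\'anyi and Euclidean balls are denoted by $B_{\He}(p,r)$ and $B_E(p,r)$. Measures are finite non-negative Borel measures. For a measure $\mu$ on $\He$, let
\[ c_s(\mu)=\sup_{p\in\He,\,r>0}\frac{\mu(B_{\He}(p,r))}{r^s},\qquad I_3(\mu)=\iint\frac{d\mu(p)\,d\mu(p')}{d_{\He}(p,p')^3}. \]
For a measure $\nu$ on $\R$, the constant $c_\alpha(\nu)$ is defined in the same way using intervals. By Frostman's lemma (see \cite{howroyd}), if $A$ is analytic and $0<s<\dim A$, then some compact subset of $A$ carries a nonzero measure $\mu$ with $c_s(\mu)<\infty$; the same is true in $\R$. The dilations $D_r(z,t)=(rz,r^2t)$ commute with every $P_\theta$. Convolution on $\He$ is $(\mu\ast_{\He}f)(p)=\int f((p')^{-1}\ast p)\,d\mu(p')$, and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ is the Euclidean Fourier transform.

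For $p=(z,t)$, define real numbers $u_\theta(p)$, $v_\theta(p)$, $w_\theta(p)$ by
\[ z=(u_\theta+iv_\theta)e^{i\theta},\qquad w_\theta=t+\tfrac12u_\theta v_\theta. \]
Then $p=(iv_\theta e^{i\theta},w_\theta)\ast(u_\theta e^{i\theta},0)$. The plane $\mathbb{V}_\theta^\perp$ will be identified with $\R^2$ in such a way that
\[ P_\theta(p)=(v_\theta(p),w_\theta(p)). \]
On this plane $d_{\He}$ is comparable to $|v-v'|+|w-w'|^{1/2}$. Direct computation gives
\begin{equation}\label{derivatives} \partial_\theta v_\theta=-u_\theta,\qquad \partial_\theta w_\theta=\tfrac12\left(v_\theta^2-u_\theta^2\right), \end{equation}
and, since $2u_\theta v_\theta=\im(z^2e^{-2i\theta})$,
\begin{equation}\label{linear} w_\theta=\gamma(\theta)\cdot\Psi,\quad\text{where}\quad \Psi(z,t)=(z^2/4,t),\quad \gamma(\theta)=(-\sin2\theta,\cos2\theta,1). \end{equation}
The map $p\mapsto(u_\theta,v_\theta,w_\theta)$ preserves Lebesgue measure. The pushforward of $f(p)\,dp$ under $P_\theta$ therefore has density
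\[ X_\theta f(v,w)=\int_{\R}f\left((u+iv)e^{i\theta},w-\tfrac12uv\right)du. \]
For a measure $m$ on $\R^2$ and $1<q<\infty$, let $\lVert m\rVert_q$ be the supremum of $\int g\,dm$ over non-negative $g\in C_c(\R^2)$ with $\lVert g\rVert_{q'}\leq1$. This is the $L^q$ norm of the density of $m$ if $m$ is absolutely continuous, and is infinite otherwise. It is lower semicontinuous under weak convergence. In particular, $\theta\mapsto\lVert P_{\theta\#}\mu\rVert_q$ is a Borel function.

The following facts about the group Fourier transform are standard; see \cite[Chapter~1]{folland} and \cite[Chapter~2]{thangavelu}. Let $h_0,h_1,\dotsc$ be the real orthonormal basis of Hermite functions of $L^2(\R)$. They satisfy
\begin{equation}\label{hermitezero} h_k(0)=0\ \text{ for odd }k,\qquad h_k(0)^2\lesssim(2k+1)^{-1/2}. \end{equation}
The operators $a=(\sigma+\partial_\sigma)/\sqrt2$ and $a^*=(\sigma-\partial_\sigma)/\sqrt2$ act by $ah_k=\sqrt k\,h_{k-1}$ and $a^*h_k=\sqrt{k+1}\,h_{k+1}$. For $\lambda>0$, the Schr\"odinger representation of $\He$ on $L^2(\R)$ is
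\[ \pi_\lambda(x+iy,t)g(\sigma)=e^{i\lambda(t-xy/2)+i\sqrt\lambda x\sigma}g(\sigma-\sqrt\lambda y), \]
or equivalently
\begin{equation}\label{generator} \pi_\lambda(z,t)=e^{i\lambda t}e^{iH},\qquad H=\sqrt{\lambda/2}\,(za+\overline za^*). \end{equation}
Write $\pi_\lambda(\mu)=\int\pi_\lambda(p)\,d\mu(p)$, and similarly for functions, so that $\pi_\lambda(\mu\ast_{\He}f)=\pi_\lambda(\mu)\pi_\lambda(f)$. For real Schwartz functions $f$, the Plancherel formula is
\begin{equation}\label{plancherel} \lVert f\rVert_2^2=\frac1{2\pi^2}\int_0^\infty\sum_k\lVert\pi_\lambda(f)h_k\rVert_2^2\,\lambda\,d\lambda. \end{equation}
The heat kernel of the sub-Laplacian at time 1,
\[ W(z,t)=\frac1{8\pi^2}\int_{\R}e^{i\lambda t}\frac{\lambda}{\sinh\lambda}e^{-\frac14|z|^2\lambda\coth\lambda}\,d\lambda, \]
is a non-negative Schwartz function with integral 1. Its dilates $W_r=r^{-4}W\circ D_{1/r}$ satisfy
\begin{equation}\label{heat} \pi_\lambda(W_r)h_k=e^{-r^2\Lambda_k}h_k,\qquad\text{where }\Lambda_k=(2k+1)\lambda. \end{equation}

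\begin{lemma}\label{smoothing} Let $\mu$ be supported in $B_{\He}(0,2)$, let $1\leq s\leq4$ and let $r>0$. Then
\begin{equation}\label{heatL2} \lVert\mu\ast_{\He}W_r\rVert_2^2\lesssim\iint r^{-4}\left(1+\frac{d_{\He}(p,p')}r\right)^{-5}d\mu(p)\,d\mu(p')\lesssim r^{s-4}\mu(\He)c_s(\mu), \end{equation}
and for every $\theta$,
\begin{equation}\label{heatLinfty} \lVert X_\theta(\mu\ast_{\He}W_r)\rVert_\infty\lesssim r^{s-4}c_s(\mu). \end{equation}
\end{lemma}
\begin{proof} The kernel satisfies $W_r(p)\lesssim r^{-4}(1+\lVert p\rVert_{\He}/r)^{-10}$. Every point of $\He$ is at distance at least $d_{\He}(p,p')/2$ from one of $p$ and $p'$, so expanding the square gives the first inequality in \eqref{heatL2}. The second follows by summing over dyadic annuli.

A value of $X_\theta f$ is the integral of $f$ over a line $\ell(u)=p_0\ast(ue^{i\theta},0)$, and $d_{\He}(\ell(u),\ell(u'))=|u-u'|$. If $\ell(u_p)$ is a point of $\ell$ nearest to $p$, then $d_{\He}(p,\ell(u))\geq\max\{d_{\He}(p,\ell),|u-u_p|/2\}$. Hence
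\[ \int(\mu\ast_{\He}W_r)(\ell(u))\,du\lesssim r^{-3}\int\left(1+\frac{d_{\He}(p,\ell)}r\right)^{-8}d\mu(p). \]
For $\rho\leq1$, the part of $B_{\He}(0,2)$ within distance $\rho$ of $\ell$ is covered by $O(1/\rho)$ balls of radius $2\rho$, so it has $\mu$-measure $\lesssim c_s(\mu)\rho^{s-1}$. This bound also holds for $\rho>1$, since $\mu(\He)\lesssim c_s(\mu)$. Summing over dyadic $\rho\geq r$ gives \eqref{heatLinfty}. \end{proof}

The next lemma is a projection-slice formula for the group Fourier transform.

\begin{lemma}\label{slice} If $f$ is a real Schwartz function on $\He$, then for every $\theta$,
\begin{equation}\label{sliceformula} \lVert X_\theta f\rVert_2^2=\frac1\pi\int_0^\infty\Big\lVert\sum_ke^{-ik\theta}h_k(0)\,\pi_\lambda(f)h_k\Big\rVert_2^2\,\lambda^{1/2}\,d\lambda. \end{equation}
Consequently,
\begin{equation}\label{averaged} \int_0^\pi\lVert X_\theta f\rVert_2^2\,d\theta\lesssim\int_0^\infty\sum_k\Lambda_k^{-1/2}\lVert\pi_\lambda(f)h_k\rVert_2^2\,\lambda\,d\lambda. \end{equation}
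\end{lemma}
\begin{proof} The integral kernel of $\pi_\lambda(f)$ is the Schwartz function
\[ \mathcal K(\sigma,\sigma')=\lambda^{-1/2}\iint f\left(x+i\frac{\sigma-\sigma'}{\sqrt\lambda},t\right)e^{i\lambda t+i\sqrt\lambda x(\sigma+\sigma')/2}\,dx\,dt. \]
Its Hermite expansion in $\sigma'$ converges in the Schwartz topology, which gives $\mathcal K(\cdot,0)=\sum_kh_k(0)\pi_\lambda(f)h_k$. On the other hand, the substitution $w=t+xv/2$ gives
\[ \mathcal K(\sqrt\lambda v,0)=\lambda^{-1/2}\int X_0f(v,w)e^{i\lambda w}\,dw. \]
Since $X_0f$ is real, Plancherel's theorem in $w$ yields \eqref{sliceformula} for $\theta=0$.

In general $X_\theta f=X_0f^\theta$, where $f^\theta(z,t)=f(e^{i\theta}z,t)$. Let $U$ be the unitary operator with $Uh_k=e^{ik\theta}h_k$. Then $UaU^{-1}=e^{-i\theta}a$, so $U\pi_\lambda(z,t)U^{-1}=\pi_\lambda(e^{-i\theta}z,t)$ by \eqref{generator}. Thus $\pi_\lambda(f^\theta)h_k=e^{-ik\theta}U\pi_\lambda(f)h_k$, and \eqref{sliceformula} follows.

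By \eqref{hermitezero}, only even $k$ contribute to \eqref{sliceformula}, and the corresponding exponentials are orthogonal on $[0,\pi]$. Since $\lambda^{1/2}h_k(0)^2\lesssim\lambda\Lambda_k^{-1/2}$, this proves \eqref{averaged}. \end{proof}

\begin{lemma}\label{offdiagonal} If $\mu$ is supported in $B_{\He}(0,2)$, then for $R\geq1$, $\lambda>0$ and $l\geq k$,
\[ \left|\langle\pi_\lambda(\mu)h_k,\pi_\lambda(\mu)h_l\rangle\right|\leq\mu(\He)^2\,2^{-(l-k)/R}e^{8\sqrt{\Lambda_l}/R}. \]
\end{lemma}
\begin{proof} The inner product equals $\iint\langle\pi_\lambda((p')^{-1}\ast p)h_k,h_l\rangle\,d\mu(p)\,d\mu(p')$. It is therefore enough to bound $|\langle e^{iH}h_k,h_l\rangle|$, where $H$ is as in \eqref{generator} and $|z|\leq4$. Let $n=l-k$. For $m\leq l$, the operator $H$ maps $\spn\{h_0,\dotsc,h_{m-1}\}$ into $\spn\{h_0,\dotsc,h_m\}$ with norm at most $|z|\sqrt{2\lambda m}\leq4\sqrt{\Lambda_l}$. Hence the derivatives of $\tau\mapsto\langle e^{i\tau H}h_k,h_l\rangle$ of order less than $n$ vanish at $\tau=0$, and the $n$-th derivative is bounded by $\lVert H^nh_k\rVert_2\leq(4\sqrt{\Lambda_l})^n$. By Taylor's theorem,
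\[ |\langle e^{iH}h_k,h_l\rangle|\leq\frac{(4\sqrt{\Lambda_l})^n}{n!}\leq2^{-n}e^{8\sqrt{\Lambda_l}}. \]
The left-hand side is also at most 1, so the right-hand side may be raised to the power $1/R$. \end{proof}

Two Euclidean results will be needed in Section~\ref{intersections}. The first is H\"ormander's oscillatory integral estimate (see also \cite[Chapter~IX, Section~1]{stein}).

\begin{theorem}[\cite{hormander}]\label{hormandertheorem} Let $\Phi$ be a smooth real function on $\R^3\times\R^3$, let $b\in C_c^\infty(\R^3\times\R^3)$, and suppose that $\det\left(\partial^2\Phi/\partial p\,\partial y\right)\neq0$ on $\supp b$. Then for $R\geq1$ and $g\in L^2(\R^3)$,
\[ \int\left|\int e^{-iR\Phi(p,y)}b(p,y)g(p)\,dp\right|^2dy\leq C_{\Phi,b}R^{-3}\lVert g\rVert_2^2. \]
\end{theorem}

The second is decoupling for the light cone. The curve $\gamma$ from \eqref{linear} is a circle on this cone, and the form below follows from the usual one by rescaling and splitting into boundedly many pieces.

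\begin{theorem}[{\cite[Theorem~1.2]{BD}}]\label{decoupling} Let $R>0$ and $0<\rho<1/100$. Partition an interval of length at most 1 into intervals $I$ of length $\rho^{1/2}$, of which the last may be shorter. Suppose that each $G_I\in L^6(\R^3)$ has Fourier transform supported in the $\rho R$-neighbourhood of
\[ \{r\gamma(\theta):\theta\in I,\ R/2\leq|r|\leq2R\}. \]
Then for every $\epsilon>0$,
\[ \Big\lVert\sum_IG_I\Big\rVert_6\leq C_\epsilon\rho^{-\epsilon}\Big(\sum_I\lVert G_I\rVert_6^2\Big)^{1/2}. \]
\end{theorem}

\section{Projections}\label{projections}

The third inequality below implies part (2) of Theorem~\ref{main}, and it will be used again for part (1).

\begin{theorem}\label{quantitative} Let $\mu$ be a measure supported in $B_{\He}(0,2)$. Then
\begin{equation}\label{energybound} \int_0^\pi\lVert P_{\theta\#}\mu\rVert_2^2\,d\theta\leq CI_3(\mu). \end{equation}
If $3<s<4$ and $1<q<\frac{5-s}{4-s}$, then
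\begin{equation}\label{Lqbound} \int_0^\pi\lVert P_{\theta\#}\mu\rVert_q^q\,d\theta\leq C_{s,q}\,\mu(\He)c_s(\mu)^{q-1}. \end{equation}
If $3<s<4$ and $4-s<\alpha\leq1$, then for every measure $\nu$ on $[0,\pi]$,
\begin{equation}\label{fractalbound} \int\lVert P_{\theta\#}\mu\rVert_2^2\,d\nu(\theta)\leq C_{s,\alpha}\,c_\alpha(\nu)\mu(\He)c_s(\mu). \end{equation}
\end{theorem}
\begin{proof} Each $\mu\ast_{\He}W_r$ is a real Schwartz function, and $X_\theta(\mu\ast_{\He}W_r)\to P_{\theta\#}\mu$ weakly as $r\to0$. By lower semicontinuity and Fatou's lemma, it suffices to prove the three inequalities with $X_\theta(\mu\ast_{\He}W_{2^{-n}})$ in place of $P_{\theta\#}\mu$, uniformly in $n$. Let $g_k=\pi_\lambda(\mu)h_k$, which depends on $\lambda$. By \eqref{plancherel} and \eqref{heat},
\begin{equation}\label{heatplancherel} \int_0^\infty\sum_ke^{-2r^2\Lambda_k}\lVert g_k\rVert_2^2\,\lambda\,d\lambda=2\pi^2\lVert\mu\ast_{\He}W_r\rVert_2^2. \end{equation}
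Since $\Lambda^{-1/2}$ is a constant multiple of $\int_0^\infty e^{-2r^2\Lambda}\,dr$, it follows from \eqref{averaged}, \eqref{heatplancherel} and \eqref{heatL2} that
\begin{align*} \int_0^\pi\lVert X_\theta(\mu\ast_{\He}W_{2^{-n}})\rVert_2^2\,d\theta&\lesssim\int_0^\infty\lVert\mu\ast_{\He}W_r\rVert_2^2\,dr\\
&\lesssim\iint\int_0^\infty r^{-4}\left(1+\frac{d_{\He}(p,p')}r\right)^{-5}dr\,d\mu(p)\,d\mu(p'). \end{align*}
The inner integral is a constant multiple of $d_{\He}(p,p')^{-3}$, which proves \eqref{energybound}.

For the other two inequalities, write $\mu\ast_{\He}W_{2^{-n}}=f_0+\dotsb+f_n$, where
\[ f_0=\mu\ast_{\He}W_1,\qquad f_j=\mu\ast_{\He}(W_{2^{-j}}-W_{2^{1-j}})\quad(j\geq1). \]
By \eqref{heatLinfty},
\begin{equation}\label{piecesup} \lVert X_\theta f_j\rVert_\infty\lesssim2^{j(4-s)}c_s(\mu)\qquad(j\geq0). \end{equation}
Since $\lVert X_\theta f_0\rVert_1=\mu(\He)$, this gives $\lVert X_\theta f_0\rVert_q^q\lesssim\mu(\He)c_s(\mu)^{q-1}$ for all $\theta$ and $q$, which is enough for the term $j=0$.

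Let $j\geq1$ and $R=2^j$. Then $\pi_\lambda(f_j)h_k=m(\Lambda_k)g_k$, where
\[ 0\leq m(\Lambda)=e^{-\Lambda/R^2}-e^{-4\Lambda/R^2}\leq e^{-\Lambda/R^2}\min\{1,3\Lambda/R^2\}. \]
In particular $\Lambda^{-1/2}m(\Lambda)^2\lesssim R^{-1}e^{-2\Lambda/R^2}$. Put $F(\theta)=\lVert X_\theta f_j\rVert_2^2$. By \eqref{averaged}, \eqref{heatplancherel} and \eqref{heatL2},
\begin{equation}\label{pieceL2} \int_0^\pi F(\theta)\,d\theta\lesssim R^{-1}\lVert\mu\ast_{\He}W_{1/R}\rVert_2^2\lesssim R^{3-s}\mu(\He)c_s(\mu). \end{equation}
For $q\geq2$, combining this with \eqref{piecesup} gives
\[ \int_0^\pi\lVert X_\theta f_j\rVert_q^q\,d\theta\lesssim R^{3-s+(4-s)(q-2)}\mu(\He)c_s(\mu)^{q-1}. \]
The exponent of $R$ is negative when $q<(5-s)/(4-s)$, so the triangle inequality proves \eqref{Lqbound} for $q\geq2$. The case $1<q<2$ follows from the case $q=2$ by H\"older's inequality, since $P_{\theta\#}\mu$ has mass $\mu(\He)$.

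To prove \eqref{fractalbound}, it will be shown that $F$ is essentially constant at scale $R^{-1}$. Expanding the square in \eqref{sliceformula} gives
\[ F(\theta)=\frac1\pi\sum_{k,l}e^{i(l-k)\theta}h_k(0)h_l(0)\int_0^\infty m(\Lambda_k)m(\Lambda_l)\langle g_k,g_l\rangle\,\lambda^{1/2}\,d\lambda, \]
where absolute convergence is a consequence of the bounds that follow. By Lemma~\ref{offdiagonal} and the inequality $8x-x^2/2\leq32$,
\[ m(\Lambda_k)m(\Lambda_l)|\langle g_k,g_l\rangle|\lesssim\mu(\He)^2\,2^{-|l-k|/R}e^{-(\Lambda_k+\Lambda_l)/(2R^2)}. \]
Write $F(\theta)=\sum_{d\in\mathbb Z}F_de^{id\theta}$. The Cauchy--Schwarz inequality in $k$, and then \eqref{hermitezero}, give
\begin{align*} |F_d|&\lesssim\mu(\He)^2\,2^{-|d|/R}\sum_kh_k(0)^2\int_0^\infty e^{-(2k+1)\lambda/R^2}\lambda^{1/2}\,d\lambda\\
&\lesssim\mu(\He)^2\,2^{-|d|/R}R^3\sum_k(2k+1)^{-2}. \end{align*}
Let $N=10jR$, so that $\sum_{|d|>N}|F_d|\lesssim R^{-6}\mu(\He)^2$. Let $V_N$ be the de la Vall\'ee Poussin kernel. Its Fourier coefficients lie in $[0,1]$ and equal 1 for $|d|\leq N$, and $|V_N(\theta)|\lesssim N(1+N\dist(\theta,2\pi\mathbb Z))^{-2}$. Hence
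\[ F(\theta)\lesssim\int_0^{2\pi}|V_N(\theta-\theta')|F(\theta')\,d\theta'+R^{-6}\mu(\He)^2, \]
and $\int|V_N(\theta-\theta')|\,d\nu(\theta)\lesssim N^{1-\alpha}c_\alpha(\nu)$. The function $F$ is $\pi$-periodic, $\mu(\He)\lesssim c_s(\mu)$, and $\nu([0,\pi])\lesssim c_\alpha(\nu)$. Thus \eqref{pieceL2} yields
\[ \int\lVert X_\theta f_j\rVert_2^2\,d\nu(\theta)\lesssim j\,2^{j(4-s-\alpha)}c_\alpha(\nu)\mu(\He)c_s(\mu). \]
Since $s+\alpha>4$, the square roots of these bounds are summable in $j$, and \eqref{fractalbound} follows. \end{proof}

\begin{remark}\label{sharpq} The range of $q$ in \eqref{Lqbound} cannot be enlarged. Let $m$ be an Ahlfors $(s-3)$-regular measure on $[0,1/8]$, and let $d\mu=dx\,dm(y)\,dt$ on $[0,1/8]^3$. A Kor\'anyi ball of radius $r$ lies over a disc of radius $r$ and has vertical fibres of length at most $r^2$, so $c_s(\mu)<\infty$. For small $\theta>0$, the function $v_\theta=y\cos\theta-x\sin\theta$ maps $\supp\mu$ into an $O(\theta)$-neighbourhood of $\supp m$. Therefore $P_{\theta\#}\mu$ is supported in a set of area $\lesssim\theta^{4-s}$, and H\"older's inequality gives $\lVert P_{\theta\#}\mu\rVert_q^q\gtrsim\theta^{-(4-s)(q-1)}$. This is not integrable when $q\geq(5-s)/(4-s)$. \end{remark}

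\begin{proof}[Proof of Theorem~\ref{main}(2)] Let $3<s<\dim A$, and let $\mu$ be a nonzero measure on a compact subset of $A$ with $c_s(\mu)<\infty$. After a dilation, $\mu$ is supported in $B_{\He}(0,1)$. The set $Z=\{\theta\in[0,\pi):\lVert P_{\theta\#}\mu\rVert_2=\infty\}$ is Borel. By \eqref{fractalbound}, $\nu(Z)=0$ whenever $4-s<\alpha\leq1$ and $c_\alpha(\nu)<\infty$, so $\dim_EZ\leq4-s$ by Frostman's lemma. If $\theta\notin Z$, then $P_\theta(A)$ contains the support of a nonzero absolutely continuous measure, and so has positive area. Letting $s\to\dim A$ completes the proof. \end{proof}

\begin{remark}\label{sharpexceptional} Theorem~\ref{main}(2) is the Heisenberg analogue of a theorem of Falconer \cite{falconer}, and its sharpness is inherited from the planar examples of \cite{KM,falconer}. For completeness, let $1<d<2$, let $\delta_k\to0$, and put $q_k=\lceil\delta_k^{1-d}\rceil$ and $q_k'=\lceil\delta_k^{d-2}/k\rceil$. For a sequence of positive integers $n=(n_k)$, let
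\[ E(n)=\{x\in[0,1]:\dist(x,n_k^{-1}\mathbb Z)\leq\delta_k\text{ for all }k\}. \]
If $\delta_k$ decreases fast enough, then $E(qq')$, $E(q)$ and $E(q')$ have dimensions $1$, $d-1$ and $2-d$ respectively (see \cite[Examples~4.6 and~4.7]{falconerbook}). The compact set $A=E(qq')\times E(q)\times[0,1]$ then has $\dim A\geq d+2$, by a product measure as in Remark~\ref{sharpq}. If $-\cot\theta\in E(q')$, then on $A$ the quantity $x-y\cot\theta$ is within $O(\delta_k)$ of $(q_kq_k')^{-1}\mathbb Z$ for every $k$. Since $q_kq_k'\delta_k\to0$, the set $v_\theta(A)$ has length zero, and $P_\theta(A)$ has area zero. The exceptional set thus has dimension at least $2-d$. By Theorem~\ref{main}(2), its dimension is exactly $2-d$, and $\dim A=d+2$. \end{remark}

\section{Intersections}\label{intersections}

For a measure $\mu$ on $\He$ and $M\geq1$, let $\mu_{\theta,M}$ be the measure on $\R^2$ defined by
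\[ \int g\,d\mu_{\theta,M}=\int\int_{-1}^1g\left(v_\theta(p)+\frac\sigma M,\,w_\theta(p)\right)d\sigma\,d\mu(p). \]
This is $P_{\theta\#}\mu$ smoothed at scale $M^{-1}$ in the horizontal direction only.

\begin{theorem}\label{horizontal} Let $2<s<4$ and $0<\beta<1$, and suppose that
\begin{equation}\label{alphacondition} \max\left\{3+\beta-s,\ 2-\frac s2\right\}<\alpha\leq1. \end{equation}
Let $B\subseteq B_{\He}(0,1)$ be a closed Euclidean ball, and let $J\subseteq[0,\pi]$ be a compact interval with $0<|J|\leq1$, such that
\begin{equation}\label{transverse} u_\theta(p)\neq0\qquad\text{for all }\theta\in J\text{ and }p\in2B. \end{equation}
If $\mu$ is a measure on $B$ with $c_s(\mu)\leq1$, and $\nu$ is a measure on $J$ with $c_\alpha(\nu)\leq1$, then for all $M\geq1$,
\[ \int\lVert\mu_{\theta,M}\rVert_{6/5}^{6/5}\,d\nu(\theta)\leq CM^{(1-\beta)/5}, \]
where $C$ depends only on $s$, $\alpha$, $\beta$, $B$ and $J$.
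\end{theorem}
\begin{proof} Fix $0<\kappa<1/100$ such that $|u_\theta(p)|\geq4\kappa$ for $\theta\in J$ and $p\in2B$. Let $\epsilon>0$ be small, depending on $s$, $\alpha$ and $\beta$. Implicit constants may depend on these parameters and on $B$ and $J$. In particular, $\mu$ and $\nu$ have mass $\lesssim1$.

Let $\phi\geq0$ be an even Schwartz function on $\R$, with $\phi\geq1$ on $[-1,1]$ and $\supp\widehat\phi\subseteq[-1,1]$. Let $\varphi$ be a real even Schwartz function with $\widehat\varphi=1$ on $[-1,1]$ and $\supp\widehat\varphi\subseteq[-2,2]$. Write $\phi_M=M\phi(M\cdot)$, $\varphi_R=R\varphi(R\cdot)$ and $\psi_R=\varphi_R-\varphi_{R/2}$. Let $L$ be the least power of 2 with $M\leq\kappa L^{1-\epsilon}$, so that $M\leq L\lesssim M^{1/(1-\epsilon)}$.

The measure $\mu_{\theta,M}$ is supported in the square $Q=(-3,3)^2$. It is dominated by the weak limit, as $R\to\infty$, of the Euclidean convolutions $P_{\theta\#}\mu\ast(\phi_M\otimes\varphi_R)$. Hence
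\begin{multline}\label{highlow} \lVert\mu_{\theta,M}\rVert_{6/5}\leq\lVert P_{\theta\#}\mu\ast(\phi_M\otimes\varphi_L)\rVert_{6/5}\\
+\sum_{R>L}\lVert P_{\theta\#}\mu\ast(\phi_M\otimes\psi_R)\rVert_{L^{6/5}(Q)}, \end{multline}
where $R$ runs over powers of 2. It must be shown that the right-hand side has norm $\lesssim M^{(1-\beta)/6}$ in $L^{6/5}(\nu)$.

\emph{Low frequencies.} By \eqref{alphacondition}, there exists $s'$ with
\[ \max\{s,4-\alpha\}<s'<\min\{4,s+1-\beta\}. \]
Let $\delta=L^{-1}$, let $\eta$ be the $L^1$-normalised indicator function of $B_{\He}(0,\delta)$, and let $\mu'=\mu\ast_{\He}\eta$, which is supported in $B_{\He}(0,2)$. For $r\geq\delta$, $\mu'(B_{\He}(p,r))\leq\mu(B_{\He}(p,2r))\lesssim r^s$. For $r<\delta$, $\mu'(B_{\He}(p,r))\lesssim r^4\delta^{s-4}$, because $\mu'$ has density $\lesssim\delta^{s-4}$. Therefore $c_{s'}(\mu')\lesssim L^{s'-s}$.

The function
\[ \Theta(v,w)=ML(1+M|v|)^{-2}(1+L|w|)^{-2} \]
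has integral $\lesssim1$ and satisfies $|\phi_M\otimes\varphi_L|\lesssim\Theta$. Since $M\leq L$, it changes by a bounded factor under translations of Euclidean length $O(\delta)$. If $p\in B$ and $p'\in B_{\He}(0,\delta)$, then $|P_\theta(p\ast p')-P_\theta(p)|\lesssim\delta$ in the Euclidean norm. Averaging over $p'$ gives the pointwise bound
\[ |P_{\theta\#}\mu\ast(\phi_M\otimes\varphi_L)|\lesssim P_{\theta\#}\mu'\ast\Theta. \]
By Young's inequality, and \eqref{fractalbound} applied to $\mu'$ with exponent $s'$,
\[ \int\lVert P_{\theta\#}\mu\ast(\phi_M\otimes\varphi_L)\rVert_2^2\,d\nu(\theta)\lesssim L^{s'-s}\lesssim M^{1-\beta}, \]
if $\epsilon$ is small enough. The corresponding $L^1$ norms are $\lesssim1$, and $\int|g|^{6/5}\leq(\int|g|)^{4/5}(\int|g|^2)^{1/5}$ on any measure space. The first term of \eqref{highlow} therefore satisfies the required bound.

\emph{High frequencies.} Fix a power of two $R>L$, and let $K=\phi_M\otimes\psi_R$. It will be shown that
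\begin{equation}\label{high} \left(\int\lVert P_{\theta\#}\mu\ast K\rVert_{L^{6/5}(Q)}^{6/5}\,d\nu(\theta)\right)^{5/6}\lesssim R^{2\epsilon}\left(R^{4-s-2\alpha}M^\alpha\right)^{1/6}. \end{equation}
This suffices. Indeed, $4-s-2\alpha<0$ and $4-s-\alpha<1-\beta$ by \eqref{alphacondition}, so for small $\epsilon$ the sum of \eqref{high} over $R>L\geq M$ is $\lesssim M^{2\epsilon+(4-s-\alpha)/6}\leq M^{(1-\beta)/6}$.

Let $\chi$ be a smooth real function equal to 1 on $B$ and supported in the interior of $2B$. For an interval $I\subseteq J$ and a function $f(\theta,v,w)=f_\theta(v,w)$, define
\[ S_If(p)=\chi(p)\int_I(f_\theta\ast K)(P_\theta(p))\,d\nu(\theta). \]
Norms of $f$ are taken with respect to the product of $\nu$ and Lebesgue measure, and norms of $S_If$ with respect to Lebesgue measure on $\R^3$. Since $K$ is even, by duality \eqref{high} will follow from
\begin{equation}\label{dual} \left|\int S_Jf\,d\mu\right|\lesssim R^{2\epsilon}\left(R^{4-s-2\alpha}M^\alpha\right)^{1/6}\lVert f\rVert_6, \end{equation}
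for bounded Borel functions $f$ vanishing outside $J\times Q$.

The first step towards \eqref{dual} is the $L^2$ bound
\begin{equation}\label{SL2} \lVert S_J\rVert_{L^2\to L^2}\lesssim R^{-\alpha/2}. \end{equation}
Since $M\leq\kappa R$, the bounded function $\widehat K$ is supported in $R\Omega$, where
\[ \Omega=\{\xi\in\R^2:|\xi_1|\leq\kappa,\ 1/2\leq|\xi_2|\leq2\}. \]
The adjoint of $S_J$ sends $g$ to the function $\theta\mapsto X_\theta(\chi g)\ast K$. By Plancherel's theorem,
\begin{equation}\label{adjoint} \lVert S_J^*g\rVert_2^2\lesssim R^2\int_\Omega\int_J|Tg(\xi,\theta)|^2\,d\nu(\theta)\,d\xi, \end{equation}
where
\[ Tg(\xi,\theta)=\int e^{-iR\Phi(p,\xi,\theta)}\chi(p)g(p)\,dp,\qquad\Phi(p,\xi,\theta)=\xi_1v_\theta(p)+\xi_2w_\theta(p). \]
To compute the mixed Hessian of $\Phi$ at a given $\theta$, use the volume preserving coordinates $(u,v,w)=(u_\theta,v_\theta,w_\theta)$ for $p$. By \eqref{derivatives},
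\[ \nabla_{(\xi,\theta)}\Phi=\left(v,\ w,\ -\xi_1u+\tfrac12\xi_2(v^2-u^2)\right). \]
The Jacobian of this vector with respect to $(u,v,w)$ has absolute value $|\xi_1+\xi_2u|$, which is at least $\kappa$ on $2B\times\Omega\times J$. Apply Theorem~\ref{hormandertheorem} with $y=(\xi,\theta)$ to the amplitudes $\chi$ and $\chi\partial_\theta\Phi$, each multiplied by a cutoff in $y$ which equals 1 on $\Omega\times J$ and is supported close to this set. This gives
\[ \int_\Omega\int_J\left(|Tg|^2+R^{-2}|\partial_\theta Tg|^2\right)d\theta\,d\xi\lesssim R^{-3}\lVert g\rVert_2^2. \]
Divide $J$ into $R$ equal intervals $J'$. Each has $\nu(J')\lesssim R^{-\alpha}$, and by the fundamental theorem of calculus,
\[ \sup_{\theta\in J'}|Tg(\xi,\theta)|^2\lesssim R\int_{J'}\left(|Tg|^2+R^{-2}|\partial_\theta Tg|^2\right)d\theta. \]
The right-hand side of \eqref{adjoint} is therefore $\lesssim R^2R^{1-\alpha}R^{-3}\lVert g\rVert_2^2$, which proves \eqref{SL2}.

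The bound \eqref{SL2} also holds for each $S_I$, since $S_If=S_J(f1_I)$, where $1_I$ is the indicator function of $\{\theta\in I\}$. Moreover $\lVert S_I\rVert_{L^\infty\to L^\infty}\lesssim\nu(I)$, because $\lVert K\rVert_1\lesssim1$. By interpolation,
\[ \lVert S_If\rVert_6\lesssim R^{-\alpha/6}\nu(I)^{2/3}\lVert f1_I\rVert_6. \]
Now let
\[ \rho=MR^{\epsilon-1}\in[R^{-1},\kappa], \]
and partition $J$ into intervals $I$ of length $\rho^{1/2}$ as in Theorem~\ref{decoupling}. Since $\sum_I\nu(I)^2\lesssim\rho^{\alpha/2}$, H\"older's inequality gives
\begin{equation}\label{pieces} \sum_I\lVert S_If\rVert_6^2\lesssim R^{-\alpha/3}\Big(\sum_I\nu(I)^2\Big)^{2/3}\lVert f\rVert_6^2\lesssim(\rho/R)^{\alpha/3}\lVert f\rVert_6^2. \end{equation}

The next step is to decouple. By \eqref{transverse}, the $z$-coordinates of the points of $2B$ lie in an open half-plane bounded by a line through the origin. The map $\Psi$ from \eqref{linear} is thus a diffeomorphism on a neighbourhood of $2B$. Let $\Psi^{-1}$ be its inverse there, and define
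\[ F_I=(S_If)\circ\Psi^{-1},\qquad b_{\theta,\xi_1}=\left(\chi e^{i\xi_1v_\theta}\right)\circ\Psi^{-1}, \]
both extended by zero outside $\Psi(2B)$. By Fourier inversion and \eqref{linear},
\begin{equation}\label{representation} F_I(x)=\frac1{4\pi^2}\int_I\int_{\R^2}\widehat K(\xi)\widehat{f_\theta}(\xi)\,b_{\theta,\xi_1}(x)\,e^{i\xi_2\gamma(\theta)\cdot x}\,d\xi\,d\nu(\theta). \end{equation}
On the support of $\widehat K$, $|\xi_1|\leq M$ and $R/2\leq|\xi_2|\leq2R$. For such $\xi_1$, the function $b=b_{\theta,\xi_1}$ is supported in a fixed compact set, and its derivatives of order $n$ are $O_n(M^n)$. Hence
\begin{equation}\label{amplitudedecay} |\widehat b(\zeta)|\leq C_n(1+|\zeta|/M)^{-n}\qquad(\zeta\in\R^3,\ n\geq0). \end{equation}
Let $\omega$ be an even Schwartz function on $\R^3$, with $\widehat\omega=1$ on $B_E(0,1/2)$ and $\supp\widehat\omega\subseteq B_E(0,1)$, and write $\omega_r=r^3\omega(r\cdot)$. Define $G_I$ by replacing $b$ with $b\ast\omega_{\rho R}$ in \eqref{representation}. Then the functions $G_I$ satisfy the Fourier support hypothesis of Theorem~\ref{decoupling}. Since $\rho R=MR^\epsilon$, the Hausdorff--Young inequality and \eqref{amplitudedecay} with $n$ large give
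\[ \lVert b-b\ast\omega_{\rho R}\rVert_6+\lVert b-b\ast\omega_{\rho R}\rVert_\infty\lesssim R^{-10}. \]
Also $\lVert\widehat K\rVert_1\lesssim R^2$, and $\lVert\widehat{f_\theta}\rVert_\infty\lesssim\lVert f_\theta\rVert_6$ since $f_\theta$ vanishes outside $Q$. It follows that
\begin{equation}\label{error} \sum_I\left(\lVert F_I-G_I\rVert_6+\lVert F_I-G_I\rVert_\infty\right)\lesssim R^{-8}\lVert f\rVert_6. \end{equation}
Let $G=\sum_IG_I$. Since $\lVert F_I\rVert_6\sim\lVert S_If\rVert_6$, Theorem~\ref{decoupling}, \eqref{error} and \eqref{pieces} give
\begin{equation}\label{Gbound} \lVert G\rVert_6\lesssim R^\epsilon(\rho/R)^{\alpha/6}\lVert f\rVert_6\leq R^{2\epsilon}\left(MR^{-2}\right)^{\alpha/6}\lVert f\rVert_6. \end{equation}

It remains to integrate against $\widetilde\mu=\Psi_\#\mu$. If $p\in B$ and $r\leq1$, then $p^{-1}\ast B_E(p,r)$ lies in a set $\{|z|\leq r,\ |t|\lesssim r\}$, which is covered by $O(1/r)$ Kor\'anyi balls of radius $r$. Thus $\mu(B_E(p,r))\lesssim r^{s-1}$. Since $\Psi$ is bi-Lipschitz on $B$, it follows that $\widetilde\mu(B_E(x,r))\lesssim r^{s-1}$ for all $x$ and $r$. The function $|\omega_{8R}|\ast\widetilde\mu$ therefore has $L^1$ norm $\lesssim1$ and $L^\infty$ norm $\lesssim R^{4-s}$. The Fourier transform of $G$ is supported in $B_E(0,4R)$, so $G=G\ast\omega_{8R}$, and
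\[ \int|G|\,d\widetilde\mu\leq\lVert G\rVert_6\big\lVert\,|\omega_{8R}|\ast\widetilde\mu\big\rVert_{6/5}\lesssim R^{(4-s)/6}\lVert G\rVert_6. \]
Finally, $\int S_Jf\,d\mu=\int\sum_IF_I\,d\widetilde\mu$, which differs from $\int G\,d\widetilde\mu$ by $O(R^{-8}\lVert f\rVert_6)$ by \eqref{error}. Together with \eqref{Gbound}, this proves \eqref{dual}, and hence the theorem. \end{proof}

For $E\subseteq\mathbb{V}_\theta^\perp$ and $w\in\R$, let $E_w=\{v\in\R:(v,w)\in E\}$. This is the intersection of $E$ with the horizontal line in $\mathbb{V}_\theta^\perp$ at height $w$, on which the Kor\'anyi and Euclidean metrics agree.

\begin{theorem}\label{slices} Let $A\subseteq\He$ be analytic with $\dim A>2$, and let $0<\beta<\min\{\dim A-2,1\}$. Then there is a set $Z\subseteq[0,\pi)$ with
\begin{equation}\label{exceptionalbound} \dim_EZ\leq\max\left\{3+\beta-\dim A,\ 2-\frac{\dim A}2\right\}<1, \end{equation}
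such that for every $\theta\in[0,\pi)\setminus Z$,
\begin{equation}\label{sliceconclusion} \dim_E\,(P_\theta(A))_w\geq\beta\quad\text{for all $w$ in a set of positive length}, \end{equation}
and $\dim P_\theta(A)\geq2+\beta$.
\end{theorem}
\begin{proof} Let $\alpha<1$ be larger than the maximum in \eqref{exceptionalbound}. It will first be shown that the set of $\theta$ for which \eqref{sliceconclusion} fails has dimension at most $\alpha$. Choose $s\in(2,\dim A)$ and $\beta'\in(\beta,1)$ so that \eqref{alphacondition} holds with $\beta'$ in place of $\beta$. After a dilation, there is a nonzero measure $\mu_0$ with $c_s(\mu_0)\leq1$, supported in a compact subset of $A\cap B_{\He}(0,1/2)$. The $t$-axis has dimension $2<s$, so it has $\mu_0$-measure zero, and there is a point $p_0\in\supp\mu_0$ off this axis. Then $u_\theta(p_0)$ vanishes for only one $\theta\in[0,\pi)$. By countable stability of dimension, it suffices to consider $\theta$ in a compact interval $J$, of length at most 1, on which $u_\theta(p_0)\neq0$. Choose a Euclidean ball $B\subseteq B_{\He}(0,1)$ centred at $p_0$ and small enough for \eqref{transverse} to hold. Let $\mu$ be the restriction of $\mu_0$ to $B$, which is nonzero.

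By Theorem~\ref{horizontal} with exponent $\beta'$, the Borel function
\[ \Sigma(\theta)=\sum_{j\geq0}2^{-j(1-\beta)/5}\lVert\mu_{\theta,2^j}\rVert_{6/5}^{6/5} \]
is $\nu$-integrable for every measure $\nu$ on $J$ with $c_\alpha(\nu)\leq1$. By Frostman's lemma, the set $\{\theta\in J:\Sigma(\theta)=\infty\}$ has dimension at most $\alpha$.

Fix $\theta\in J$ with $\Sigma(\theta)<\infty$. The measure $\mu_{\theta,1}$ is absolutely continuous, and its marginal in the $w$ variable is twice that of $P_{\theta\#}\mu$. Hence the latter marginal is absolutely continuous, and there is a disintegration
\[ \int g\,dP_{\theta\#}\mu=\int_{\R}\int_{\R}g(v,w)\,dm_w(v)\,dw. \]
For a.e.~$w$, the measure $m_w$ is carried by the compact set $(P_\theta(\supp\mu))_w\subseteq(P_\theta(A))_w$, and $m_w\neq0$ for all $w$ in a set of positive length. The density of $\mu_{\theta,2^j}$ at $(v,w)$ is
\[ m_{w,j}(v):=2^jm_w\left([v-2^{-j},v+2^{-j}]\right). \]
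Since $\Sigma(\theta)<\infty$, Tonelli's theorem shows that for a.e.~$w$ there is a finite $C_w$ with
\[ \lVert m_{w,j}\rVert_{L^{6/5}(\R)}\leq C_w2^{j(1-\beta)/6}\qquad\text{for all }j\geq0. \]
Fix such a $w$. If $Y$ is a union of $N$ intervals of length $2^{-j}$, and $Y'$ is the $2^{-j}$-neighbourhood of $Y$, then by H\"older's inequality,
\[ m_w(Y)\leq\int_{Y'}m_{w,j}(v)\,dv\leq C_w\left(3N2^{-j\beta}\right)^{1/6}. \]
A subset of $\R$ of dimension less than some $\beta_1<\beta$ is contained, for every $j_0$, in a union $\bigcup_{j\geq j_0}Y_j$, where $Y_j$ consists of at most $2^{j\beta_1}$ intervals of length $2^{-j}$. The last inequality shows that such a set is $m_w$-null. Thus $\dim_E(P_\theta(A))_w\geq\beta$ for a.e.~$w$ with $m_w\neq0$, which is \eqref{sliceconclusion}. Letting $\alpha$ decrease to the maximum in \eqref{exceptionalbound} shows that the set $Z$ on which \eqref{sliceconclusion} fails satisfies \eqref{exceptionalbound}.

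For the last assertion, suppose that $E\subseteq\mathbb{V}_\theta^\perp$ has $\dim E<2+\beta$, and choose $0<\beta_1<\beta$ with $\mathcal H_{\He}^{2+\beta_1}(E)=0$. For each $n$, the set $E$ can be covered by rectangles $U_i\times V_i$, with $|U_i|=r_i$, $|V_i|=r_i^2$ and $\sum_ir_i^{2+\beta_1}<2^{-n}$. The function $w\mapsto\sum_ir_i^{\beta_1}1_{V_i}(w)$ has integral less than $2^{-n}$, so these functions tend to zero a.e.~as $n\to\infty$. Since $E_w$ is covered by those $U_i$ with $w\in V_i$, it follows that $\dim_EE_w\leq\beta_1$ for a.e.~$w$. Hence \eqref{sliceconclusion} implies that $\dim P_\theta(A)\geq2+\beta$. \end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)] If $\dim A>2$, apply Theorem~\ref{slices} along a sequence of values of $\beta$ increasing to $\min\{\dim A-2,1\}$. Each exceptional set has Lebesgue measure zero, and outside their union $\dim P_\theta(A)\geq\min\{\dim A,3\}$.

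For Borel sets $A$ with $\dim A\leq2$, the inequality $\dim P_\theta(A)\geq\dim A$ holds for a.e.~$\theta$ by the main theorem of \cite{FO}. It extends to analytic sets with $\dim A\leq2$, since by Frostman's lemma these contain compact subsets of dimension arbitrarily close to $\dim A$. \end{proof}

\end{document}
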